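\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\one}{\mathbf{1}}

\title{Strong approximation for Markoff quads and Markoff--Hurwitz varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D72, 37P25, 20B15, 57K20}

\begin{document}

\begin{abstract}
The Markoff--Hurwitz equation in $n$ variables is preserved by $n$ involutions. For $n=4$ these describe the mapping class group action on Markoff quads. We prove strong approximation for every $n\geq4$: modulo any integer without small prime factors, the involutions act transitively on the solutions in which no two coordinates vanish modulo the same prime. We also show that the permutation group induced modulo a large prime is alternating or symmetric. Integer solutions ordered by height equidistribute in residue classes, and almost all of them have only composite coordinates. The starting point is the pair of relations behind the McShane identity, read in characteristic $p$.
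\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

When a group action produces the integer solutions of an equation, one wants to know how fast the solutions grow and which residue classes they reach. For the Markoff--Hurwitz equations the first question has been answered. We answer the second, away from finitely many primes.

\medskip\noindent
\textbf{Markoff--Hurwitz equations:} For a nonzero integer $a$, the equation
\begin{equation}\label{MH}
x_1^2+\dots+x_n^2=a\,x_1\cdots x_n
\end{equation}
is preserved by the \emph{flips} $m_i$, which replace $x_i$ by $a\prod_{j\neq i}x_j-x_i$. They define an action of the free product $\Gamma$ of $n$ groups of order two. We write $\Gamma^+$ for the subgroup of even words. When $a=n$, every positive integer solution is obtained from $(1,\dots,1)$ by a unique element of $\Gamma$ \cite{Hur}. Sharpening work of Baragar \cite{BarExp}, Gamburd, Magee and Ronan \cite{GMR} proved that for $n\geq4$
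\begin{equation}\label{GMR}
\#\{\text{positive solutions with }\max x_i\leq R\}\sim c\,(\log R)^{\beta},
\end{equation}
where $c>0$ and $\beta=\beta(n)>1$.

\medskip\noindent
\textbf{Simple geodesics:} Huang and Norbury \cite{HN} gave the case $n=4$ a geometric meaning. A \emph{Markoff quad} is a solution of
\[
(y_1+y_2+y_3+y_4)^2=y_1y_2y_3y_4 .
\]
Such quads record the traces of one-sided simple closed geodesics on thrice-punctured projective planes, and their flips are mapping classes. Squaring the coordinates of a solution of \eqref{MH} and rescaling gives a quad. Huang and Norbury classified the positive integral quads. They also derived a McShane identity from a vertex relation and an edge relation, following Bowditch \cite{Bow}. Hu, Tan and Zhang \cite{HTZ} obtained such an identity for every $n$.

\medskip\noindent
\textbf{Strong approximation:} For $n=3$, Baragar \cite{BarThesis} conjectured that every nonzero solution modulo a prime is reached from $(1,1,1)$. Bourgain, Gamburd and Sarnak \cite{BGS} proved this for almost all primes, and deduced that almost all Markoff numbers are composite. Chen \cite{Chen} obtained all large primes by showing that orbit sizes are divisible by $p$, and Martin \cite{Mar} found an elementary proof of that divisibility. Meiri and Puder \cite{MP} identified the permutation group for a set of primes of density one, and treated square-free moduli. Other cubic surfaces are handled in \cite{KN,Jiang}. All of these results concern surfaces. To our knowledge, the corresponding statements for $n\geq4$ have not been proved before.

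\subsection{Regular solutions}

If two coordinates of a solution vanish modulo $p$, then every flip acts modulo $p$ by a change of sign. For $n\geq4$ such solutions form a family of tiny orbits, which has to be set aside.

\begin{dfn}
A solution modulo $q$ is \emph{regular} if each prime factor of $q$ divides at most one of its coordinates. The set of regular solutions of \eqref{MH} is denoted by $V^\circ(\Z/q)$.
\end{dfn}

This set is $\Gamma$-invariant. Modulo a prime, the finite group
\[
E=\{\kappa\in(\F_p^*)^n\mid \kappa_1^2=\dots=\kappa_n^2=\kappa_1\cdots\kappa_n\}
\]
acts on it by coordinatewise multiplication and commutes with $\Gamma$.

\subsection{Main results}

For each $n\geq4$ there is a constant $p_0=p_0(n)>n$ for which the following hold.

\begin{thm}[Strong approximation]\label{th:sa}
Let $q$ be coprime to $a$ and have no prime factor below $p_0$. Then $\Gamma^+$ acts transitively on $V^\circ(\Z/q)$. In particular, for $a=n$, a solution modulo $q$ is the reduction of a positive integer solution if and only if it is regular.
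\end{thm}

\begin{remark}
The threshold must depend on $n$. If $a=n$ and $p$ divides $n-2$, then every flip fixes $(1,\dots,1)$ modulo $p$. The value of $p_0$ that the proof gives is very large, and we say nothing about smaller primes.
\end{remark}

\begin{thm}[Permutation group]\label{th:alt}
If $p\geq p_0$ is a prime not dividing $a$, then $\Gamma$ induces the alternating or the symmetric group on $V^\circ(\F_p)/E$.
\end{thm}

\begin{thm}[Equidistribution]\label{th:equi}
Let $a=n$ and let $q$ have no prime factor below $p_0$. As $R\to\infty$, the positive solutions with $\max x_i\leq R$ become equidistributed in $V^\circ(\Z/q)$. For every $J$, the proportion of them in which some coordinate has at most $J$ distinct prime factors tends to $0$.
\end{thm}

For Markoff quads there is a quadratic obstruction. Write $\chi$ for the Legendre symbol modulo $p$. The \emph{type} of a regular quad is $(\chi(y_1),\dots,\chi(y_4))$, where a zero entry is assigned the product of the other three symbols.

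\begin{thm}[Markoff quads]\label{th:quads}
For a prime $p\geq p_0(4)$, the regular Markoff quads modulo $p$ form exactly eight orbits under flips, distinguished by their types. Every regular quad lifts to a positive integral quad if and only if $\chi(3)=-1$ or $\chi(2)=\chi(5)=-1$.
\end{thm}

\begin{thm}[Other level sets]\label{th:levels}
Let $p\geq p_0$ be prime, $a\in\F_p^*$ and $k\in\F_p$. The regular solutions of $\sum x_i^2=a\prod x_i+k$ form a single $\Gamma$-orbit, apart from a set whose size is bounded in terms of $n$.
\end{thm}

\begin{remark}
Theorem~\ref{th:levels} relies on the preprint \cite{Jiang}. That preprint could also replace the use of \cite{CZ} below, but Theorems~\ref{th:sa}--\ref{th:quads} are proved without it. Only Theorem~\ref{th:alt} uses the classification of finite simple groups.
\end{remark}

The plan of Section~\ref{sec:prime}, which enlarges rotation orders and then joins conics by Weil's bound, comes from \cite{BGS}. The sum in Lemma~\ref{count} is Martin's. For $n\geq4$ it no longer gives divisibility of orbit sizes by $p$, but its error term has a favourable sign. The use of unipotent rotations and blocks in Section~\ref{sec:para} is modelled on \cite{MP}. The insertion argument in Section~\ref{sec:growth} is in the spirit of Kesten's pattern theorem \cite{Kes}.

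\section{Flips over a finite field}\label{sec:flips}

In this section and the next we work with the more general equation
\begin{equation}\label{gen}
c_1x_1^2+\dots+c_nx_n^2=a\,x_1\cdots x_n+k,\qquad a,c_i\in\F_p^*,\quad k\in\F_p .
\end{equation}
Its flips are $x_i\mapsto c_i^{-1}a\prod_{j\neq i}x_j-x_i$. Through Section~\ref{sec:para}, the prime $p$ is large in terms of $n$, and all implied constants depend only on $n$.

Let $\epsilon_{ij}$ change the signs of $x_i$ and $x_j$. These maps commute with the flips. Let $\hat\Gamma$ be the direct product of $\Gamma$ with the group they generate. Unless another group is named, an \emph{orbit} is a $\hat\Gamma$-orbit of regular solutions.

\subsection{The vertex and edge relations}

\begin{lem}\label{count}
Let $k=0$ and let $O$ be an orbit. Let $O^*$ consist of its points with no zero coordinate, and put $O^0=O\setminus O^*$. Then
\[
(n-2)|O^*|+|O^0|\equiv0\pmod p,\qquad\text{and}\qquad |O^*|\geq \frac p{2n}.
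\]
\end{lem}

\begin{proof}
Let $O_i$ be the set of $x\in O$ with $x_j\neq0$ for all $j\neq i$. On it define
\[
\Psi_i=\frac{c_ix_i}{a\prod_{j\neq i}x_j}.
\]
The flip $m_i$ preserves $O_i$ and satisfies the edge relation $\Psi_i+\Psi_i\circ m_i=1$. Hence $2\sum_{O_i}\Psi_i=|O_i|$ in $\F_p$. Now $\Psi_i$ vanishes on $O_i\setminus O^*$, and on $O^*$ we have the vertex relation $\sum_i\Psi_i=1$. Summing over $i$ gives
\[
2|O^*|\equiv\sum_i|O_i|=n|O^*|+|O^0|,
\]
which is the congruence. Flipping the zero coordinate of a point of $O^0$ gives a point of $O^*$, so $|O^0|\leq n|O^*|$. Thus $(n-2)|O^*|+|O^0|$ is a positive multiple of $p$ and is at most $2n|O^*|$.
\end{proof}

\subsection{Conics}

Choose square roots in $\overline{\F}_p$, and put $\xi_i=\sqrt{c_i}\,x_i$ and $A=a/\prod\sqrt{c_i}$. Freezing all coordinates except $x_i$ and $x_j$ gives the \emph{$\{i,j\}$-conic}
\[
\xi_i^2+\xi_j^2-t\,\xi_i\xi_j=-K,\qquad
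t=t_{ij}=A\prod_{l\neq i,j}\xi_l,\quad K=K_{ij}=\sum_{l\neq i,j}\xi_l^2-k .
\]
The \emph{twist} $T_{ij}=m_jm_i$ acts on $(x_i,x_j)$ by a matrix in $\SL_2(\F_p)$ of trace $t^2-2$. If $t=\lambda+\lambda^{-1}$, its eigenvalues are $\rho^{\pm1}$, where $\rho=\lambda^2$. The \emph{order} of the conic is the multiplicative order of $\rho$. It divides $p-1$ or $p+1$.

We will use two elementary counts.
\begin{itemize}
\item[(C1)] At most $p^{3/4+o(1)}$ values of $t^2$ have order less than $p^{3/4}$.
\item[(C2)] At most $O(N^{n^2})$ solutions with no zero coordinate have all their conics of order at most $N$.
\end{itemize}
The first holds because $p^2-1$ has $p^{o(1)}$ divisors. For the second, each $t_{ij}^2$ has at most $N^2$ possible values. Together these values determine the ratios $\xi_i^2/\xi_j^2=t_{jl}^2/t_{il}^2$, and then $\xi_1^{2(n-2)}$.

If $t^2\neq4$, there are linear coordinates $w,w'$ over $\overline{\F}_p$ with
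\begin{equation}\label{eigen}
\xi_i=w+w',\qquad \xi_j=\lambda w+\lambda^{-1}w',\qquad ww'=b:=\frac{K}{t^2-4}.
\end{equation}
The twist sends $(w,w')$ to $(\rho w,\rho^{-1}w')$.

Call a conic \emph{smooth} if $t^2\neq4$ and $K\neq0$. It is then a torsor under the special orthogonal group $\T$ of its quadratic form. This is a one-dimensional torus, and $\T(\F_p)$ is cyclic of order $p-1$ or $p+1$. It contains $T_{ij}$, and it contains $-1=\epsilon_{ij}$.

Let $m$ be the odd one of the numbers $(p\pm1)/2$. Let $\G$ be the one-dimensional torus with $2m$ rational points, viewed as the $2m$-th roots of unity. A smooth conic is
\begin{itemize}
\item \emph{long} if its order is at least $p^{3/4}$;
\item \emph{full} if $\rho^2$ has order $m$.
\end{itemize}
For a full conic, $T_{ij}$ and $-1$ generate $\T(\F_p)$, so the whole conic lies in one orbit. Full conics are long, and all points of long conics are regular.

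The next lemma uses two disjoint pairs of indices, and so is particular to $n\geq4$.

\begin{lem}\label{cross}
Suppose the $\{1,2\}$-conic through a regular point has order $N>2$. Then the $T_{12}$-orbit of that point is parametrised by the $N$-th roots of unity $u$. Along it:
\begin{enumerate}
\item each of $\xi_1$, $t_{34}$ and $K_{34}$ takes any given value at most four times;
\item $t_{34}=f(u)$ for a Laurent polynomial $f$ with exponents in $\{-2,0,2\}$, such that $f^2-4$ is not a square in $\overline{\F}_p(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $N>2$, we have $t^2\neq0,4$, and the frozen coordinates are nonzero. By regularity $(w,w')\neq(0,0)$. Inverting $\lambda$ if necessary, we may assume $w\neq0$. Along the $T_{12}$-orbit, $w=w_0u$ and
\[
\xi_1=w+b/w,\qquad \xi_1\xi_2=\lambda w^2+tb+\lambda^{-1}b^2w^{-2}.
\]
Now $t_{34}=A'\xi_1\xi_2$ with $A'\neq0$, and $K_{34}=t\,\xi_1\xi_2+\text{constant}$. This proves (1).

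If $b=0$, then $f-2$ has simple zeros. If $b\neq0$, then $f-c$ has only simple zeros unless $c=A'b(t\pm2)$. These two values have nonzero sum, so they are not $2$ and $-2$. In both cases $f^2-4$ has a simple zero.
\end{proof}

\subsection{Slices}

A \emph{slice} is obtained by freezing all but three coordinates at nonzero values. If the free indices are $1,2,3$, put
\[
(X,Y,Z)=(t_{23},t_{13},t_{12})=(\kappa_1x_1,\kappa_2x_2,\kappa_3x_3).
\]
The $\kappa_i$ are constant on the slice and $\kappa_i^2\in\F_p^*$. The slice is
\begin{equation}\label{slice}
X^2+Y^2+Z^2-XYZ=D,\qquad D=A^2\Bigl(\prod_{l\geq4}\xi_l^2\Bigr)\Bigl(k-\sum_{l\geq4}\xi_l^2\Bigr)\in\F_p .
\end{equation}
Call it \emph{generic} if $D\neq4$. Note that $D$ is a polynomial of degree four in each frozen coordinate. The conic $x_1=\text{constant}$ of the slice is smooth exactly when $X^2\neq4,D$.

\section{Analysis modulo a prime}\label{sec:prime}

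We need two published estimates.

\medskip\noindent
\textbf{Weil's bound} (see \cite{Del}). Let $\mathcal Z$ be an absolutely irreducible curve over $\F_p$, and let $f_1,\dots,f_r$ be morphisms from $\mathcal Z$ to one-dimensional tori, all of bounded complexity. Let $\psi_i$ be a character of the group of rational points of the $i$-th torus. Through the Lang isogeny it defines a tame local system of rank one. Over $\overline{\F}_p$ this is a Kummer system, with an exponent $\alpha_i\in\mathbb Q/\Z$ of the same order as $\psi_i$. If $\sum_i v(f_i)\alpha_i\neq0$ for some place $v$ of $\overline{\F}_p(\mathcal Z)$, then
\[
\sum_{z\in\mathcal Z(\F_p)}\prod_i\psi_i(f_i(z))=O(\sqrt p).
\]
If every $\psi_i$ is trivial, the sum is $p+O(\sqrt p)$.

\medskip\noindent
\textbf{The Corvaja--Zannier bound} \cite{CZ}. Consider an irreducible curve of bounded degree in $(\overline{\F}_p^*)^2$ which is not a translate of a subtorus. For $N,N'$ prime to $p$, it has
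\[
O\bigl((NN')^{1/3}+NN'/p\bigr)
\]
points $(u,v)$ with $u^N=v^{N'}=1$.

\subsection{Local analysis}

\begin{prop}\label{oneslice}
All long conics of a generic slice $\Sigma$ lie in a single orbit $O(\Sigma)$.
\end{prop}

\begin{proof}
Take the free indices to be $1,2,3$. On $\G(\F_p)$, the indicator function of the condition that $\rho^2$ has order $m$ is
\begin{equation}\label{vino}
\frac{\varphi(m)}m\sum_{e\mid m}\frac{\mu(e)}{\varphi(e)}\sum_{\operatorname{ord}\psi=e}\psi(\rho).
\end{equation}
All characters here have odd order. The coefficient of the trivial character is $p^{-o(1)}$, and the absolute values of the coefficients sum to $p^{o(1)}$.

\emph{Step 1: every $T_{23}$-orbit on a long conic $x_1=\text{constant}$ meets a full conic $x_3=\text{constant}$.}
Identify the conic with $\T$ by a point of the given $T_{23}$-orbit. That $T_{23}$-orbit becomes a subgroup $H\subset\T(\F_p)$ with $|H|\geq p^{3/4}$. By \eqref{eigen}, on the conic
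\[
Z=w_0u+\frac b{w_0u},\qquad b=\frac{X^2-D}{X^2-4}.
\]
Here $b\neq0$ by smoothness, and $b\neq1$ because $D\neq4$. So $Z^2-4$ has simple zeros, and the curve
\[
\mathcal Z=\{(u,\rho)\in\T\times\G\mid Z^2=\rho+2+\rho^{-1}\}
\]
is absolutely irreducible.

Above $u=\infty$ there are two places, at which $(v(u),v(\rho))=(-1,\pm2)$. Let $\psi'$ be any character of $\T(\F_p)$ and let $\psi$ have odd order. If $-\alpha_{\psi'}\pm2\alpha_\psi$ both vanish, then both characters are trivial. So Weil's bound applies to every other product $\psi'(u)\psi(\rho)$.

Expand the indicator function of $H$ in characters and use \eqref{vino}. The number of points of $\mathcal Z(\F_p)$ with $u\in H$ and $\rho^2$ of order $m$ is at least $p^{3/4-o(1)}-p^{1/2+o(1)}$. Only $O(1)$ of them have $Z^2=D$, and the others lie on full conics.

\emph{Step 2: any two full conics $x_1=\alpha$ and $x_1=\alpha'$ lie in the same orbit.}
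If $\alpha^2=\alpha'^2$, a sign change suffices, so suppose not. Consider the curve of pairs $(x_3,\rho)$ with $\rho\in\G$ and $Z^2=\rho+2+\rho^{-1}$. Over $\overline{\F}_p$ it is parametrised by $Z=\lambda+\lambda^{-1}$ and $\rho=\lambda^2$.

The conic determined by $x_3$ meets the conic $x_1=\alpha$ in a rational point when the discriminant
\[
f_\alpha=\kappa_2^{-2}\bigl((X^2-4)(\lambda-\lambda^{-1})^2+4(D-4)\bigr),\qquad X=\kappa_1\alpha,
\]
is a square in $\F_p$. Since $D\neq4$ and $X^2\neq4,D$, the function $f_\alpha$ has four simple zeros. None of them is a zero of $f_{\alpha'}$.

Hence Weil's bound applies to each product $\psi(\rho)\chi(f_\alpha)^e\chi(f_{\alpha'})^{e'}$ with $e,e'\in\{0,1\}$, other than the trivial one. Use one of these zeros if $(e,e')\neq(0,0)$, and the place $\lambda=0$ otherwise. So $p^{1-o(1)}$ values of $x_3$ give a full conic that meets both given conics.

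Step 1 holds for any permutation of the three indices. Applying it at most twice joins every point of a long conic to a full conic $x_1=\text{constant}$. Step 2 then finishes the proof.
\end{proof}

\subsection{Global analysis}

\begin{prop}\label{giant}
The orbit $O(\Sigma)$ is the same orbit $O_*$ for every generic slice $\Sigma$. For each $l$ it contains $\gg p^{n-2}$ points with $x_l=0$. The group $\Gamma^+$ is transitive on $O_*$.
\end{prop}

\begin{proof}
Let $i$ be a free index of $\Sigma$ and $j$ a frozen one. Freeze $x_i$ and free $x_j$. By (C1) and \eqref{slice}, for all but $o(p)$ values of $x_i$ the result is a generic slice $\Sigma'$ that shares a long conic with $\Sigma$. Then $O(\Sigma')=O(\Sigma)$.

Using such exchanges, make $1,2,3$ the free indices. Two further exchanges replace the value of a frozen coordinate by any value outside a set of size $o(p)$. Do this for $x_4,\dots,x_n$ in turn. We find that $O(\Sigma')=O(\Sigma)$ for $(1-o(1))p^{n-3}$ of the slices $\Sigma'$ with free indices $1,2,3$. Any two families of this size intersect, which proves the first claim.

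Almost all of these slices have $D\neq0,4$. In such a slice, $(\frac12+o(1))p$ values of $x_3$ give a long conic with $-K_{12}/c_2$ a nonzero square. That conic contains a point with $x_1=0$. The second claim follows by symmetry.

The abelian group $\hat\Gamma/\Gamma^+$ permutes the $\Gamma^+$-orbits in $O_*$ transitively. So an element that fixes one of them fixes all. If $z\in O_*$ has $z_l=0$ and $i,j,l$ are distinct, then
\[
\epsilon_{ij}z=m_im_jz\qquad\text{and}\qquad m_iz=\epsilon_{il}z .
\]
The first equality shows that every $\epsilon_{ij}$ acts trivially on the set of $\Gamma^+$-orbits. The second then shows that every $m_i$ does.
\end{proof}

\begin{prop}\label{prime}
If $k=0$, then $\Gamma^+$ acts transitively on the regular solutions of \eqref{gen}.
\end{prop}

\begin{proof}
Let $O$ be an orbit, and let $N$ be the largest order of a conic through one of its points. Lemma~\ref{count} and (C2) give $N\gg p^{1/n^2}$. Assume that $N$ is attained by a $\{1,2\}$-conic, and consider the $T_{12}$-orbit described in Lemma~\ref{cross}.

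The curve $f(u)=v+v^{-1}$ is irreducible, since $f^2-4$ is not a square. It is not a translate of a subtorus, since both $v=0$ and $v=\infty$ occur above $u=\infty$. By the maximality of $N$, each $N$-th root of unity $u$ gives a point of this curve with $v^{2d}=1$, for some $d\leq N$ dividing $p^2-1$. The Corvaja--Zannier bound yields
\[
N\leq p^{o(1)}\bigl(N^{2/3}+N^2/p\bigr).
\]
As $N\gg p^{1/n^2}$, this forces $N\geq p^{4/5}$.

By Lemma~\ref{cross}(1) and (C1), all but $p^{3/4+o(1)}$ points of the $T_{12}$-orbit lie on a long $\{3,4\}$-conic. For all but $O(1)$ of them, the slice with free indices $2,3,4$ is defined and generic, because $x_1$ varies while $x_5,\dots,x_n$ do not. Hence $O=O_*$, and Proposition~\ref{giant} applies.
\end{proof}

\subsection{Markoff quads}

\begin{proof}[Proof of Theorem~\ref{th:quads}]
The four symbols in a type have product $1$. Given such a vector of signs, choose $c_1,\dots,c_4\in\F_p^*$ with these symbols, and write $c_1c_2c_3c_4=a^2$. The map $y_i=c_ix_i^2$ sends the regular solutions of \eqref{gen} with $k=0$ to regular quads of that type. It is onto these quads, because the sign of $x_1x_2x_3x_4$ can be adjusted.

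The map intertwines the flips. Indeed, if $x_4'$ is the flip of $x_4$, then
\[
c_4x_4^2+c_4x_4'^2=y_1y_2y_3-2(y_1+y_2+y_3).
\]
By Proposition~\ref{prime}, each of the eight types is one orbit.

By \cite{HN}, every positive integral quad comes, through flips and permutations, from one of
\[
\begin{array}{llll}
(1,5,24,30),&(1,6,14,21),&(1,8,9,18),&(1,9,10,10),\\
(2,3,10,15),&(2,5,5,8),&(3,3,6,6),&(4,4,4,4).
\end{array}
\]
The type $(-,-,-,-)$ can only come from a quad in this list with no square entry. These are $(2,3,10,15)$, $(2,5,5,8)$ and $(3,3,6,6)$. Inspecting them shows that the type occurs exactly when $\chi(3)=-1$ or $\chi(2)=\chi(5)=-1$.

In that case the types with two minus signs occur too. They come from $(1,8,9,18)$ if $\chi(2)=-1$, and from $(1,5,24,30)$ otherwise. The remaining type comes from $(4,4,4,4)$.
\end{proof}

\subsection{Other level sets}

\begin{proof}[Proof of Theorem~\ref{th:levels}]
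Jiang \cite{Jiang} proves the following. For $p>10^{180}$ and $D\neq4$, the three flips act transitively on those points of \eqref{slice} which are trace triples of generating pairs of $\SL_2(\F_p)$.

By Macbeath's classification \cite{Mac}, there is an absolute constant $N_0$ with this property: if $D\neq4$, a point of \eqref{slice} is such a triple whenever it has at most one zero coordinate and lies on a conic of order greater than $N_0$. In particular this holds for the points of long conics.

Suppose a regular solution lies on a $\{1,2\}$-conic whose order exceeds a large enough absolute constant. By Lemma~\ref{cross}(1), its $T_{12}$-orbit contains a point that lies in a generic slice with free indices $2,3,4$ and has a $\{3,4\}$-conic of order greater than $N_0$. Jiang's theorem puts this point in $O_*$.

So every regular solution outside $O_*$ has all its conics of bounded order. By (C2), only $O(1)$ of them have no zero coordinate, and each of the others is a flip of one of these.
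\end{proof}

\section{Parabolic lines}\label{sec:para}

We return to equation \eqref{MH}. Let $P_{ij}\subset V^\circ(\F_p)$ be the set where $t_{ij}=\pm2$ and $K_{ij}\neq0$. When $t_{12}=2$, the conic is $(x_1-x_2)^2=-K_{12}$, and
\[
T_{12}(x_1,x_2)=(x_1,x_2)+2(x_2-x_1)(1,1).
\]
A sign change reduces the case $t_{12}=-2$ to this one. So the $T_{ij}$-orbits in $P_{ij}$ are affine lines with $p$ points. We call them \emph{parabolic lines}. The element
\[
U_{ij}=T_{ij}^{(p^2-1)^2}
\]
agrees with $T_{ij}$ on $P_{ij}$ and fixes all other points.

Parabolic lines exist. Choose nonzero $x_5,\dots,x_n$ so that $b=2/(ax_5\cdots x_n)$ and $s=\sum_{l\geq5}x_l^2$ satisfy $s\neq\pm2b$. With $x_4=b/x_3$ we have $t_{12}=2$ and
\[
-K_{12}=-\frac{x_3^4+sx_3^2+b^2}{x_3^2}.
\]
The quartic has distinct roots, so by Weil's bound this is a nonzero square for some $x_3$.

We will repeatedly use the following observation.
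\begin{itemize}
\item[(P)] Along a parabolic line in $P_{12}$, the function $t_{1j}=t_{12}x_2/x_j$ is affine and nonconstant for each $j\geq3$. The two points where it equals $\pm2$ belong to $P_{1j}$.
\end{itemize}
For the last assertion, $x_2^2=x_j^2$ at those points, and so $K_{1j}=K_{12}$.

\subsection{Blocks}

\begin{lem}\label{block}
A block for the action of $\Gamma$ on $V^\circ(\F_p)$ that contains a parabolic line is all of $V^\circ(\F_p)$.
\end{lem}

\begin{proof}
Let the block $B$ contain a parabolic line $L\subset P_{12}$. Then $T_{12}B=B$. For $j\geq3$, (P) gives points of $L$ with $t_{1j}=2$ and with $t_{1j}=1$. These are fixed by $T_{1j}^p$ and $T_{1j}^3$ respectively. Both powers therefore preserve $B$, and hence so does $T_{1j}$. The twists $T_{12},\dots,T_{1n}$ generate $\Gamma^+$, which is transitive by Proposition~\ref{prime}.
\end{proof}

\subsection{Strong approximation}

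\begin{prop}\label{normal}
Let $M$ be prime to $p$, and let $\Gamma_M\subset\Gamma^+$ be the normal closure in $\Gamma$ of the elements $T_{ij}^M$. Then $\Gamma_M$ is transitive on $V^\circ(\Z/p^r)$ for every $r\geq1$.
\end{prop}

\begin{proof}
The orbits of $\Gamma_M$ on $V^\circ(\F_p)$ are blocks, and one of them contains a parabolic line. So Lemma~\ref{block} settles the case $r=1$.

Regular points are smooth points of \eqref{MH} modulo $p$. This is clear if one coordinate vanishes. Otherwise a singular point would have $\Psi_i=\frac12$ for all $i$, forcing $p\mid n-2$. So for $s\geq1$, each fibre of $V^\circ(\Z/p^{s+1})\to V^\circ(\Z/p^s)$ is a torsor under the tangent space at its reduction $\bar x$ modulo $p$. It suffices to realise every translation of such a fibre by an element of $\Gamma_M$.

Suppose $x$ reduces to $\bar y\in P_{ij}$. The matrix of $T=T_{ij}$ at $x$ is $I+Q$, where $Q^2=(t^2-4)T\equiv0\pmod p$. As $p\geq5$, the binomial theorem gives $T^p\equiv I+pQ\pmod{p^2}$. Hence
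\[
T^{Mp^s}x\equiv x+Mp^s\,(T\bar y-\bar y)\pmod{p^{s+1}}.
\]
Conjugating by $g\in\Gamma$ gives the translation by $M\,dg(T\bar y-\bar y)$ on all fibres above $g\bar y$.

Let $W(\bar x)$ be the span of all the vectors $dg(T_{ij}\bar y-\bar y)$ with $\bar y\in P_{ij}$ and $g\bar y=\bar x$. This family of subspaces is $\Gamma$-equivariant. By transitivity, it is enough to show that $W$ is the whole tangent space at one point.

Take a parabolic line $L$ with $t_{12}=2$, and project tangent vectors to their last $n-2$ coordinates. The kernel of the projection is the direction of $L$, which lies in $W$. The image of $W$ is constant along $L$, because $T_{12}$ does not change those coordinates. By (P), for each $j\geq3$ some point of $L$ lies in $P_{1j}$, and there the image contains the $j$-th basis vector. So $W$ is the whole tangent space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sa}]
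We use induction on the number of prime factors of $q$. Write $q=q'p^r$, where $p$ is the largest prime factor of $q$ and $p\nmid q'$. Put $M=|\SL_2(\Z/q')|$. All prime factors of $M$ are less than $p$.

Each $T_{ij}^M$ acts trivially modulo $q'$, and hence so does $\Gamma_M$. By Proposition~\ref{normal}, $\Gamma_M$ is transitive modulo $p^r$. By induction, $\Gamma^+$ is transitive modulo $q'$. The Chinese remainder theorem gives transitivity modulo $q$.

For $a=n$, the positive solutions form the orbit of $(1,\dots,1)$, and this point is regular modulo $q$.
\end{proof}

\subsection{The permutation group}

Put $\Omega=V^\circ(\F_p)/E$. The exponent of $E$ divides $2(n-2)$. It follows that $U_{ij}$ acts on $\Omega$ with order $p$, and that its support is the image of $P_{ij}$.

\begin{lem}\label{prim}
The action of $\Gamma$ on $\Omega$ is primitive.
\end{lem}

\begin{proof}
Consider a block system on $V^\circ(\F_p)$ with more than one block, all of them $E$-invariant. By Lemma~\ref{block}, a block that meets $P_{ij}$ is not preserved by $U_{ij}$. It therefore contains no fixed point of $U_{ij}$. So each $P_{ij}$ is a union of blocks.

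Choose $x\in P_{12}$ with no zero coordinate, and let $x'$ lie in the same block. Then $x'\in P_{12}$, and $T_{12}^sx$ and $T_{12}^sx'$ share a block for every $s\in\F_p$.

For $j\geq3$, the values of $t_{1j}$ at these two points are nonconstant affine functions of $s$. By (P), when the first equals $\pm2$, so does the second. The two functions thus agree up to sign, which gives $(x_2'/x_j')^2=(x_2/x_j)^2$. The same holds with the index $1$ in place of $2$.

Hence $x_i'=\kappa_ix_i$ with all $\kappa_i^2$ equal, and \eqref{MH} shows that $\kappa\in E$. This block, and so every block, is a single $E$-orbit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:alt}]
We have $|P_{12}|=O(p^{n-2})$ and $|V^\circ(\F_p)|\asymp p^{n-1}$. So $U_{12}$ moves fewer than a third of the points of $\Omega$.

Liebeck and Saxl \cite{LS} proved that a primitive group containing such an element lies between $A_\nu^r$ and $S_\nu\wr S_r$. Here the action is on $r$-tuples of $k$-element subsets of $\{1,\dots,\nu\}$, with $1\leq k\leq\nu/2$. We must show that $r=k=1$.

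Since $2^r\leq|\Omega|\leq p^n$, we have $r<p$. So $U_{12}$ lies in the base group $S_\nu^r$. This gives $\nu\geq p$, and then $r\leq n$. Therefore $h=T_{12}^{p\cdot n!}$ also lies in the base group. It acts nontrivially on $\Omega$ because long conics exist, and it fixes $P_{12}$ pointwise.

Thus $U_{12}$ and $h$ have disjoint nonempty supports. If they acted nontrivially in two different factors, some point would be moved by both. So they act in one and the same factor only. Let $\sigma$ and $\tau$ be the corresponding elements of $S_\nu$.

Choose $i$ moved by $\sigma$ and $j$ moved by $\tau$, with $i=j$ if possible. If $k\geq2$, some $k$-element set contains $i$ and $j$ and omits $\sigma i$ and $\tau j$. It is moved by both $\sigma$ and $\tau$, which is a contradiction. So $k=1$.

In the same way each $U_{1j}$ acts in a single factor. By (P), $U_{12}$ does not preserve the support of $U_{1j}$ for $j\geq3$. These elements therefore do not commute, and they act in the same factor. The flips $m_1$ and $m_j$ conjugate $U_{1j}$ to its inverse, so every flip fixes that factor. A primitive subgroup of $S_\nu\wr S_r$ permutes the factors transitively, so $r=1$.
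\end{proof}

\section{Growth in residue classes}\label{sec:growth}

Let $a=n$. We identify positive solutions with reduced words in the letters $1,\dots,n$, applied from left to right to $(1,\dots,1)$. Along a reduced word, each flip produces the new largest coordinate. Put
\[
z_l=\log x_l+\frac{\log n}{n-2},\qquad h(w)=\max_l z_l,\qquad \mathcal N(L)=\#\{w\mid h(w)\leq L\}.
\]
By \eqref{GMR}, $\mathcal N(L)\sim cL^\beta$. Constants may now also depend on a fixed word $b$ when one is given.

\subsection{Linear approximation}

An increasing flip replaces $x_j$ by a number between one half of $n\prod_{l\neq j}x_l$ and the whole of it. So it replaces $z_j$ by $\sum_{l\neq j}z_l$, minus an error in $[0,\log2]$.

Let $B_j$ be the matrix that replaces the $j$-th coordinate by the sum of the others, and let $B_w$ be the product of these along $w$. Set $\gamma=\log2/(n-2)$ and $\one=(1,\dots,1)$. By induction, continuing a reduced word by $w$ takes $z$ to a vector $z'$ with
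\begin{equation}\label{linear}
B_w(z-\gamma\one)\leq z'\leq B_wz
\end{equation}
entry by entry. In particular $h(w)\asymp\|w\|$, where $\|w\|$ is the largest entry of $B_w\one$. Clearly $\|w_1w_2\|\leq\|w_1\|\,\|w_2\|$.

A \emph{turn} of $w$ is a factorisation $w=w_1w_2$ in which $w_1$ ends with letters $i,j$ and $w_2$ begins with a third letter $l$.

\begin{lem}\label{turn}
At a turn, $\|w\|\geq n^{-2}\|w_1\|\,\|w_2\|$.
\end{lem}

\begin{proof}
The entries $i$ and $j$ of $B_{w_1}\one$ are its two largest, and both are at least $\|w_1\|/n$. Let $\omega$ be the row of $B_{w_2}$ indexed by the last letter of $w_2$. Its entries sum to $\|w_2\|$.

We claim that $\omega_l=0$, and that $\omega_r+\omega_s\geq\max\omega$ for distinct $r,s\neq l$. This is clear when $w_2$ is a single letter. Prefixing a letter $l'\neq l$ adds $\omega_{l'}$ to every other entry and replaces $\omega_{l'}$ by $0$. Of two distinct indices $r,s\neq l'$, one, say $r$, differs from $l$. The new entries at $r$ and $s$ then sum to at least
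\[
(\omega_r+\omega_{l'})+\omega_{l'}\geq\max\omega+\omega_{l'},
\]
which bounds the new maximum. This proves the claim.

Hence $\|w\|=\omega B_{w_1}\one\geq(\omega_i+\omega_j)\|w_1\|/n\geq n^{-2}\|w_1\|\,\|w_2\|$.
\end{proof}

\begin{lem}\label{pattern}
Let $b$ be a reduced word. Among the words with $h(w)\leq L$, only $o(L^\beta)$ do not contain $b$ as a subword of consecutive letters.
\end{lem}

\begin{proof}
Fix $J$. Cutting a word at all its turns leaves pieces that alternate between two letters, and a piece of length $s$ has norm at least $s$. By Lemma~\ref{turn}, the number of words with fewer than $J$ turns and $h(w)\leq L$ is $O_J(L(\log L)^J)$. This is $o(L^\beta)$.

Now let $w$ avoid $b$ and have at least $J$ turns. At any turn we may insert $b$, with one extra letter on each side to keep the word reduced. By Lemma~\ref{turn}, this multiplies $h$ by at most a constant $C$ independent of $J$.

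Every occurrence of $b$ in the new word overlaps the inserted letters. So the new word determines $w$ and the turn up to $O(1)$ choices. There are therefore $O(\mathcal N(CL)/J)=O(L^\beta/J)$ such words $w$. Since $J$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Equidistribution}

\begin{proof}[Proof of Theorem~\ref{th:equi}]
Fix $\eta>0$. Let $M$ be the order of the permutation group that $\Gamma$ induces on $V^\circ(\Z/q)$.

The average of $T_{1j}^e$ over $0\leq e<M$ is the orthogonal projection onto the $T_{1j}$-invariant functions. By Theorem~\ref{th:sa}, only the constants are invariant under all the $T_{1j}$. So the product of these $n-1$ projections has norm less than $1$ on functions of mean zero.

Let $j_1,\dots,j_d$ be the sequence $2,\dots,n$, repeated sufficiently often. For a uniformly random $\mathbf e\in\{0,\dots,M-1\}^d$, the image of any point under $T_{1j_d}^{e_d}\cdots T_{1j_1}^{e_1}$ is then within $\eta$ of uniform in total variation.

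Write $[j]$ for the two-letter word $1j$, which acts as $T_{1j}$. For a large multiple $S$ of $M$, define
\[
b(\mathbf e)=[2]^{3S}[3]^S\cdots[n]^S\;[j_1]^{S+e_1}\cdots[j_d]^{S+e_d}\;[2].
\]
By Lemma~\ref{pattern}, almost every word contains some $b(\mathbf e)$. Take the leftmost occurrence and let $\mathbf e$ vary. This creates no occurrence further to the left, because $[2]^{3S}$ appears in each $b(\mathbf e)$ only at the start. So these words are partitioned into classes of $M^d$ elements. Within each class, the residues modulo $q$ are within $\eta$ of uniform.

We next compare heights within a class. After the fixed initial part of $b(\mathbf e)$, every $z_l$ is $\gg S$. From then on \eqref{linear} is accurate up to a factor $1+O(1/S)$. The matrix of $[j]^s$ acts by
\[
(z_1,z_j)\mapsto\bigl(z_j+(2s-1)\theta,\ z_j+2s\theta\bigr),\qquad\theta=\sum_{l\neq1,j}z_l .
\]
As $s$ ranges over $[S,S+M)$, its entries change by a factor $1+O(M/S)$. For $S$ large enough, the heights within a class therefore agree up to a factor $1+\eta$.

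The classes that are cut by the condition $h\leq L$ contain at most
\[
\mathcal N((1+\eta)L)-\mathcal N(L/(1+\eta))=(O(\eta)+o(1))\,\mathcal N(L)
\]
words. Letting $L\to\infty$ and then $\eta\to0$ proves equidistribution.

Finally, let $q$ be the product of the primes in $[p_0,P]$. For a uniformly random point of $V^\circ(\Z/q)$, the events $p\mid x_i$, for the different primes $p\mid q$, are independent. By Proposition~\ref{giant}, each has probability $\gg1/p$. Since $\sum1/p$ diverges, the probability that at most $J$ of them occur tends to $0$ as $P\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BarThesis} A. Baragar, \emph{The Markoff equation and equations of Hurwitz}, Ph.D. thesis, Brown University, 1991.

\bibitem{BarExp} A. Baragar, \emph{The exponent for the Markoff--Hurwitz equations}, Pacific J. Math. 182 (1998).

\bibitem{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Markoff triples and strong approximation}, C. R. Math. Acad. Sci. Paris 354 (2016); full proofs in arXiv:1607.01530.

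\bibitem{Bow} B. Bowditch, \emph{Markoff triples and quasifuchsian groups}, Proc. London Math. Soc. 77 (1998).

\bibitem{Chen} W. Chen, \emph{Nonabelian level structures, Nielsen equivalence, and Markoff triples}, Ann. of Math. 199 (2024).

\bibitem{CZ} P. Corvaja and U. Zannier, \emph{Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields}, J. Eur. Math. Soc. 15 (2013).

\bibitem{Del} P. Deligne, \emph{Applications de la formule des traces aux sommes trigonom\'etriques}, in SGA $4\frac12$, Lecture Notes in Math. 569, Springer, 1977.

\bibitem{GMR} A. Gamburd, M. Magee and R. Ronan, \emph{An asymptotic formula for integer points on Markoff--Hurwitz varieties}, Ann. of Math. 190 (2019).

\bibitem{HTZ} H. Hu, S. P. Tan and Y. Zhang, \emph{Polynomial automorphisms of $\mathbb C^n$ preserving the Markoff--Hurwitz polynomial}, Geom. Dedicata 192 (2018).

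\bibitem{HN} Y. Huang and P. Norbury, \emph{Simple geodesics and Markoff quads}, Geom. Dedicata 186 (2017); arXiv:1312.7089.

\bibitem{Hur} A. Hurwitz, \emph{\"Uber eine Aufgabe der unbestimmten Analysis}, Arch. Math. Phys. 11 (1907).

\bibitem{Jiang} M. Jiang, \emph{An explicit uniform connectivity bound for generalized Markoff graphs}, arXiv:2611.24452.

\bibitem{Kes} H. Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. 4 (1963).

\bibitem{KN} N. Kingsbury-Neuschotz, \emph{Strong approximation for the relative character variety of the four-times punctured sphere}, arXiv:2603.04096.

\bibitem{LS} M. Liebeck and J. Saxl, \emph{Minimal degrees of primitive permutation groups, with an application to monodromy groups of covers of Riemann surfaces}, Proc. London Math. Soc. 63 (1991).

\bibitem{Mac} A. M. Macbeath, \emph{Generators of the linear fractional groups}, Proc. Sympos. Pure Math. 12, Amer. Math. Soc., 1969.

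\bibitem{Mar} D. Martin, \emph{A new proof of Chen's theorem for Markoff graphs}, Invent. Math. (2025).

\bibitem{MP} C. Meiri and D. Puder, \emph{The Markoff group of transformations in prime and composite moduli}, with an appendix by D. Carmon, Duke Math. J. 167 (2018).

\end{thebibliography}

\end{document}
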